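# Galvin's conjecture is equivalent to Rado's conjecture

Claude

*Autonomous unpublished manuscript*

## Annotated Content

**§1 Two conjectures and two obstructions**

[Galvin conjectured that a partial order is a union of countably many chains whenever all its suborders of cardinality $\aleph_1$ are. Whether this is consistent has been open. We define two obstructions to a cover by $\mu$ chains: a grid, and a non-special tree of antichains.]

**§2 Orders with no grid split into stacks**

[Apart from one chain, such an order is a union of $\mu$ linearly ordered families of sets, each set being incomparable with some single point.]

**§3 Almost every point is approachable**

[We prove an approachability lemma for points of a partial order.]

**§4 There is no third obstruction**

[Let $\mu=\mu^{<\mu}$, for example $\mu=\aleph_0$. A partial order is a union of $\mu$ chains iff it has no grid and its tree of antichains is special.]

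**§5 Equivalence and consistency**

[In ZFC, Galvin's conjecture is equivalent to Rado's conjecture. It holds after a strongly compact cardinal is Levy collapsed to $\aleph_2$. Both results extend to covers by $\mu=\mu^{<\mu}$ chains.]

## §1 Two Conjectures and Two Obstructions

By Dilworth's theorem [Di50], for finite $k$ a partial order is a union of $k$ chains as soon as its suborders with $k+1$ points are. For infinitely many chains, the size of the antichains no longer decides the matter. Perles [Pe63] observed that $\omega_1\times\omega_1$ has only finite antichains and is not a countable union of chains. Galvin conjectured that suborders of cardinality $\aleph_1$ still decide it; see [To11].

Rado's conjecture [Ra81] is the special case of interval orders. Todorcevic [To83] showed that it is equivalent to a statement on trees, that it is consistent relative to a large cardinal, and that it fails in $\mathbf L$. Abraham [Ab87] settled the case of orders with no infinite antichain in ZFC; see also [AbPo23]. For other restricted cases, such as finite dimension, we refer to [To11] and claim no priority. The consistency of the full conjecture is listed as open in the survey [Ho25].

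We shall prove that Rado's special case implies the full conjecture (5.1), which is therefore consistent (5.3). Throughout, $\mu$ is an infinite cardinal. For the two conjectures themselves take $\mu=\aleph_0$ and ignore limit stages below $\mu$.

**1.1 Definition.** Let $P$ be a partial order.

1) $x\parallel y$ means that $x,y$ are incomparable, and so distinct. An antichain is a set of pairwise incomparable points. For $Z\subseteq P$ let
$$Z^\perp=\{y\in P: y\parallel z\text{ for all }z\in Z\},$$
and let $x^\perp=\{x\}^\perp$.

2) $P$ is *coverable* if it is a union of at most $\mu$ chains.

3) A tree $T$ is *special* if there is $f:T\to\mu$ with $f(s)\ne f(t)$ whenever $s<_Tt$.

4) $\mathrm{GC}_\mu$ says: a partial order is coverable if all its subsets of cardinality $\le\mu^+$ are.

5) $\mathrm{RC}_\mu$ says: a tree is special if all its subsets of cardinality $\le\mu^+$ are.

Thus $\mathrm{GC}_{\aleph_0}$ is Galvin's conjecture. By [To83, Theorem 6], $\mathrm{RC}_{\aleph_0}$ is equivalent to Rado's conjecture.

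**1.2 Definition.** 1) A *grid* in $P$ is a family $\langle y_{i,\alpha}:i<\alpha<\mu^+\rangle$ of points of $P$ such that
$$i<j<\beta<\alpha\ \Rightarrow\ y_{i,\alpha}\parallel y_{j,\beta}.$$

2) An *antichain sequence* is a sequence of length $<\mu^+$ whose terms are pairwise incomparable points of $P$. If $t$ extends $s$, the terms of $t$ beyond the length of $s$ are called *new*.

3) $T(P)$ is the tree of antichain sequences of successor length, ordered by extension.

Both notions depend only on the relation $\parallel$, so they are unchanged when the order is reversed.

**1.3 Observation.** 1) The set of points of a grid is not coverable.

2) If $T'\subseteq T(P)$ and the set of last terms of members of $T'$ is coverable, then $T'$ is special.

3) $\mathrm{GC}_\mu$ implies $\mathrm{RC}_\mu$.

*Proof.* 1) Suppose $\mu$ chains cover the grid. For each $i<\mu^+$, one of them contains $y_{i,\alpha}$ for unboundedly many $\alpha$. Some $i<j$ get the same chain. Choose $\beta>j$ with $y_{j,\beta}$ in it, and then $\alpha>\beta$ with $y_{i,\alpha}$ in it. These two points are incomparable, a contradiction.

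2) Send $t$ to the index of a chain containing its last term.

3) This is well known. Given a tree $T$, fix a well ordering of it. For $T$-incomparable $s,t$, look at the first level where the branches leading to $s$ and $t$ differ. Put $s\prec t$ if the node on the branch of $s$ comes first. Then $\prec$ is a partial order whose chains are exactly the antichains of $T$. $\square_{1.3}$

## §2 Orders with No Grid Split into Stacks

Grids and the components of the incomparability graph are the tools of [Ab87] and [AbPo23]. Here we use them with no restriction on antichains. No cardinal arithmetic is assumed in this section.

**2.1 Definition.** For $B,B'\subseteq P$ write $B<B'$ if $y<y'$ for all $y\in B$ and $y'\in B'$. A *stack* is a family $\mathcal S$ of non-empty subsets of $P$ such that distinct $B,B'\in\mathcal S$ satisfy $B<B'$ or $B'<B$.

Empty sets are discarded whenever they arise in forming a stack. A set is a *union of stacks* if it is the union of the members of these stacks.

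**2.2 Observation.** 1) The members of a stack are pairwise disjoint. Shrinking each of them gives a stack.

2) Suppose $\mathcal S$ is a stack and, for each $B\in\mathcal S$, $\mathcal S_B$ is a stack of subsets of $B$. Then $\bigcup_{B\in\mathcal S}\mathcal S_B$ is a stack. In particular, the intersections of the members of one stack with those of another form a stack.

3) Suppose $F$ is connected in the graph $\parallel$, and $y\notin F$ is comparable with every point of $F$. Then $F<\{y\}$ or $\{y\}<F$.

4) The components of the graph $(P,\parallel)$ form a stack.

*Proof.* Parts 1) and 2) are immediate. For 3), no edge joins a point below $y$ to a point above $y$.

For 4), let $K\neq K'$ be components. By 3), each point of $K'$ is above all of $K$ or below all of $K$. If both cases occurred, a point of $K$ would lie strictly between two points of $K'$. This contradicts 3) for $F=K'$. $\square_{2.2}$

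**2.3 Claim.** Assume that

(a) $\sigma>\mu$ is regular, and $y_{i,\alpha}\in P$ for $i<\mu^+$, $\alpha<\sigma$;

(b) if $i<j<\mu^+$ and $\beta<\sigma$, then $y_{i,\alpha}\parallel y_{j,\beta}$ for every large enough $\alpha<\sigma$.

Then $P$ has a grid.

*Proof.* By induction on $\xi<\mu^+$ choose $e(\xi)<\sigma$ such that $y_{i,e(\xi)}\parallel y_{j,e(\eta)}$ whenever $i<j<\eta<\xi$. There are at most $\mu$ demands at each stage, and each holds on an end segment of $\sigma$. Then $\langle y_{i,e(\xi)}:i<\xi<\mu^+\rangle$ is a grid. $\square_{2.3}$

**2.4 Claim.** Assume that $K$ is a partial order with no grid, and that every subset of $K$ of cardinality $\le\mu$ has a strict upper bound in $K$. Then for some regular $\sigma>\mu$ there is a strictly increasing sequence $\langle z_\alpha:\alpha<\sigma\rangle$ cofinal in $K$.

*Proof.* Let $\sigma$ be the least cardinality of a subset of $K$ with no strict upper bound. It exists, since $K$ itself is such a subset, and $\sigma>\mu$. It is regular: otherwise we could split such a set into fewer than $\sigma$ smaller sets, bound each, and then bound the bounds.

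Fix such a set $\{v_\alpha:\alpha<\sigma\}$. Above any point of $K$ we can build a strictly increasing $\sigma$-sequence whose $\alpha$-th term is above $v_\alpha$. That sequence has no upper bound.

Suppose no strictly increasing $\sigma$-sequence is cofinal. By induction on $j<\mu^+$ choose $\langle y_{j,\alpha}:\alpha<\sigma\rangle$ and $w_j\in K$ such that:

(i) $\langle y_{j,\alpha}:\alpha<\sigma\rangle$ is strictly increasing and has no upper bound;

(ii) $w_i<y_{j,0}$ for all $i<j$;

(iii) $w_j\not\le y_{j,\alpha}$ for all $\alpha<\sigma$.

Clause (ii) can be met since $|j|\le\mu$, and (iii) since the sequence is not cofinal.

Let $i<j$ and $\beta<\sigma$. By (ii) and (iii), $y_{j,\beta}\not\le y_{i,\alpha}$ for every $\alpha$. By (i), $y_{i,\alpha}\not\le y_{j,\beta}$ for every large enough $\alpha$. So 2.3 gives a grid, a contradiction. $\square_{2.4}$

**2.5 Claim.** Assume that $K$ is a partial order with no grid. Then $K$ is a union of at most $\mu$ stacks such that, for each member $B$ of these stacks, some $a\in K$ satisfies $(\forall y\in B)(a\not<y)$.

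*Proof.* **Case 1.** Some $Z\subseteq K$ of cardinality $\le\mu$ has no strict upper bound.

For each $a\in Z$ take the stack whose only member is $\{y\in K:a\not<y\}$.

**Case 2.** There is no such $Z$.

Let $\langle z_\alpha:\alpha<\sigma\rangle$ be as in 2.4. For $y\in K$ put
$$\ell(y)=\min\{\alpha:z_\alpha\not<y\},\qquad u(y)=\min\{\alpha:y<z_\alpha\}.$$
Then:

$(*)_1$ if $y\le y'$ then $\ell(y)\le\ell(y')$ and $u(y)\le u(y')$;

$(*)_2$ if $u(y)<\ell(y')$ then $y<z_{u(y)}<y'$.

The main point is:

$(*)_3$ there is $\varepsilon<\sigma$ such that, for every $\beta<\sigma$, the function $u$ is bounded below $\sigma$ on $\{y:\varepsilon\le\ell(y)<\beta\}$.

[Why? Otherwise choose an increasing sequence $\langle\varepsilon_i:i<\mu^+\rangle$ in $\sigma$ such that $u$ is unbounded on each set $Y_i=\{y:\varepsilon_i\le\ell(y)<\varepsilon_{i+1}\}$. Choose $y_{i,\alpha}\in Y_i$ with $u(y_{i,\alpha})>\alpha$. If $i<j$ and $\alpha\ge u(y_{j,\beta})$, then
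$$\ell(y_{i,\alpha})<\ell(y_{j,\beta})\quad\text{and}\quad u(y_{i,\alpha})>u(y_{j,\beta}).$$
By $(*)_1$ these two points are incomparable. So 2.3 gives a grid.]

Let $D$ be the set of $\delta\in[\varepsilon,\sigma)$ such that $\varepsilon\le\ell(y)<\delta$ implies $u(y)<\delta$. By $(*)_3$, $D$ is a club of $\sigma$, and $\min D=\varepsilon$. For $\delta\in D$ let $\delta^*$ be the next member of $D$, and let
$$B_\delta=\{y:\delta\le\ell(y)<\delta^*\}.$$

Suppose $\delta<\delta'$ are in $D$, $y\in B_\delta$ and $y'\in B_{\delta'}$. Then $u(y)<\delta'\le\ell(y')$, so $y<y'$ by $(*)_2$. Hence the sets $B_\delta$ form a stack, and $a=z_{\delta^*}$ works for $B_\delta$.

The remaining points form the set $\{y:\ell(y)<\varepsilon\}$. Make it the only member of a second stack, with $a=z_\varepsilon$. $\square_{2.5}$

**2.6 Lemma.** Assume that $A$ is a partial order with no grid. Then $A$ is the union of one chain and at most $\mu$ stacks such that, for each member $B$ of these stacks, some $x\in A$ satisfies $B\subseteq x^\perp$.

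*Proof.* By 2.2(4) the components of $(A,\parallel)$ form a stack. In particular the one-point components together form a chain. By 2.2(2) it is enough to decompose each component $K$ with at least two points into $\mu$ stacks as required. We then merge, for each $i<\mu$, the $i$-th stacks of all the components.

Apply 2.5 to $K$ and to its reverse, and intersect the resulting stacks in pairs. This writes $K$ as a union of at most $\mu$ stacks such that each member $B$ has points $a,b\in K$ with
$$a\not<y\ \text{ and }\ y\not<b\qquad\text{for all }y\in B.$$
As $K$ is connected, there is a finite connected $F_B\subseteq K$ which has at least two points and contains $a$ and $b$. Now:

$(*)$ every $y\in B$ is incomparable with some point of $F_B$.

[Why? If $y\in F_B$, it has a neighbour in $F_B$. If $y\notin F_B$ and $(*)$ fails for $y$, then 2.2(3) gives $a<y$ or $y<b$.]

List $F_B$ as $\langle x_{B,k}:k<\omega\rangle$, with repetitions. Replace each stack $\mathcal S$ by the stacks $\{B\cap x_{B,k}^\perp:B\in\mathcal S\}$ for $k<\omega$. $\square_{2.6}$

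## §3 Almost Every Point is Approachable

From now on we assume $\mu^{<\mu}=\mu$, so $\mu$ is regular.

The argument of this section resembles two arguments of Shelah [Sh420]. In Lemma 1.4 there, approachable ordinals are found along a chain of elementary submodels. Each proper initial segment of the approaching sequence is determined by the earlier models and one of a few templates, so it appears on a list drawn up in advance. In Theorem 2.6 there, a model is regenerated in rounds. Each round adds prescribed ordinals below every regular cardinal reached so far.

We work with a point $y$ of a partial order in place of an ordinal, and with stacks in place of regular cardinals. Each round adds to the model the position of $y$ in a stack already reached. The list of initial segments may now have any cardinality, but it is indexed by a union of $\mu$ stacks. This is the notion of smallness which matters for chains. For trees, 3.4 below is a form of Todorcevic's pressing down lemma [To81].

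**3.1 Definition.** A family $J$ of subsets of $P$ is a *linear ideal* on $P$ if:

(a) it contains the empty set and all singletons, and is closed under subsets;

(b) it is closed under unions of $\mu$ sets;

(c) $\bigcup\mathcal S\in J$ for every stack $\mathcal S\subseteq J$.

It is *proper* if $P\notin J$.

Every chain belongs to every linear ideal, being the union of a stack of singletons. The coverable subsets of $P$ form a linear ideal, which we call $I[P]$. For clause (c), merge the $i$-th chains of all members of the stack, for each $i<\mu$.

Below, $\chi$ is a regular cardinal large enough for the objects under discussion.

**3.2 Definition.** Let $J$ be a linear ideal on $P$ and let $y\in P$. We say that $M$ *approaches $y$ modulo $J$* if:

(a) $M\prec(\mathcal H(\chi),\in)$, $|M|=\mu$, $\mu+1\subseteq M$, ${}^{<\mu}M\subseteq M$ and $P,J\in M$;

(b) $y$ belongs to no member of $J\cap M$;

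(c) if $\mathcal S\in M$ is a stack and $y\in B\in\mathcal S$, then $B\in M$.

By (a), every member of $M$ of cardinality $\le\mu$ is a subset of $M$.

**3.3 Lemma.** Let $J$ be a linear ideal on $P$ and let $w\in\mathcal H(\chi)$. For all $y\in P$ outside some member of $J$, there is a model containing $w$ which approaches $y$ modulo $J$.

*Proof.* **Stage A: the list.** Let $h$ range over the sequences of subsets of $P$ of length $<\mu$. By induction on the length of $h$, choose $M_h$ satisfying 3.2(a) such that $w,h\in M_h$ and $M_{h\restriction\eta}\subseteq M_h$ for all $\eta<\ell g(h)$. This is possible as $\mu^{<\mu}=\mu$. Fix an enumeration $\langle a_{h,i}:i<\mu\rangle$ of $M_h$.

Fix also a map $\xi\mapsto(\xi',\xi'')$ from $\mu$ onto $\mu\times\mu$ with $\xi'\le\xi$. For $h$ of length $\xi$ let $a_h=a_{h\restriction\xi',\xi''}$, and put:

- $\mathcal S_h=a_h$ if $a_h$ is a stack, and $\mathcal S_h=\emptyset$ otherwise;
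- $N_h=a_h$ if $a_h\in J$, and $N_h=\emptyset$ otherwise.

None of these choices depends on $y$.

**Stage B: the approach to $y$.** For $y\in P$ define $h_y(\xi)$ by induction on $\xi<\mu$. It is the member of $\mathcal S_{h_y\restriction\xi}$ which contains $y$ if there is one, and $\emptyset$ otherwise. Call $y$ *bad* if $y\in N_{h_y\restriction\xi}$ for some $\xi<\mu$.

Suppose $y$ is not bad, and let $M=\bigcup_{\xi<\mu}M_{h_y\restriction\xi}$. As $\mu$ is regular, $M$ satisfies 3.2(a), and $w\in M$. Every $a\in M$ equals $a_{h_y\restriction\xi}$ for some $\xi<\mu$.

If $a\in J$, then $y\notin a$, because $y$ is not bad. If $a$ is a stack and $y\in B\in a$, then $B=h_y(\xi)\in M_{h_y\restriction(\xi+1)}$. So $M$ approaches $y$ modulo $J$.

**Stage C: counting initial segments.** For $h$ of length $\xi$ let $X_h=\{y:h_y\restriction\xi=h\}$. The *template* of $h$ is the function $c\in{}^\xi2$ such that $c(\eta)=1$ iff $h(\eta)\ne\emptyset$. We have:

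$(*)$ for each template $c$, the non-empty sets $X_h$ with $h$ of template $c$ form a stack.

[Why? Let $h\ne h'$ have template $c$, with $X_h$ and $X_{h'}$ non-empty. Let $\eta$ be the first place where they differ. As the templates agree, $h(\eta)$ and $h'(\eta)$ are both non-empty. So they are distinct members of the same stack $\mathcal S_{h\restriction\eta}$. Finally, $X_h\subseteq h(\eta)$ and $X_{h'}\subseteq h'(\eta)$.]

The set of bad points is $\bigcup_h(X_h\cap N_h)$. By $(*)$ and 3.1(c), the part contributed by any one template belongs to $J$. There are $2^{<\mu}=\mu$ templates, so the whole set belongs to $J$. $\square_{3.3}$

**3.4 Conclusion.** Assume that $P$ has no grid and that $M$ approaches $y$ modulo a linear ideal $J$. If $A\in M$ and $y\in A\subseteq P$, then some $x\in A\cap M$ is incomparable with $y$.

*Proof.* By elementarity, $M$ contains a decomposition of $A$ as in 2.6. Its chain and each of its stacks belong to $M$. The chain is in $J$, so it does not contain $y$.

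Hence $y$ lies in a member $B$ of one of the stacks, and $B\in M$ by 3.2(c). By elementarity again, some $x\in A\cap M$ satisfies $B\subseteq x^\perp$. $\square_{3.4}$

## §4 There is No Third Obstruction

We shall diagonalize twice against a function which specializes $T(P)$. Each time the pattern is that of Kurepa's proof that the tree of well ordered sets of rationals is not special; see [To84].

The difficulty is that incomparability is not transitive. A point incomparable with the last term of an antichain sequence need not be incomparable with the earlier terms. The first diagonalization produces an ideal modulo which enough transitivity holds (4.2, 4.3). The second uses this transitivity to reach a contradiction (4.4).

**4.1 Definition.** A linear ideal $J$ on a partial order $Q$ is *narrow* if it is proper and
$$\text{every }E\subseteq Q\text{ with }E\notin J\text{ has a subset }Z\text{ with }|Z|\le\mu\text{ and }Z^\perp\in J.$$
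Here $Z^\perp$ is computed in $Q$.

**4.2 Claim.** Assume that $P$ is not coverable and $T(P)$ is special. Then some $Q\subseteq P$ carries a narrow ideal.

*Proof.* Let $f:T(P)\to\mu$ witness specialness.

A *position* is a pair $(s,B)$, where $s$ is an antichain sequence and $B\subseteq(\operatorname{Rang}s)^\perp$. Write $(s',B')\le(s,B)$ if $s'$ extends $s$ (possibly $s'=s$), all new terms of $s'$ are in $B$, and $B'\subseteq B$. This relation is transitive.

For $n<\mu$, say that $(s,B)$ *omits $n$* if $f(t)\ne n$ for every $t\in T(P)$ which properly extends $s$ and has all its new terms in $B$.

For a position $\pi=(s,B)$ and $n<\mu$ let
$$\mathcal D_{\pi,n}=\{C\subseteq B:\text{some position }(s',C)\le\pi\text{ omits }n\}.$$
This family is closed under subsets. Let $J_{\pi,n}$ consist of those subsets of $B$ which are unions of at most $\mu$ stacks, all of whose members are singletons or belong to $\mathcal D_{\pi,n}$. By 2.2(1),(2), $J_{\pi,n}$ is a linear ideal on $B$. It includes $\mathcal D_{\pi,n}$.

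$(*)_1$ If $B\notin J_{\pi,n}$, then $J_{\pi,n}$ is a narrow ideal on $B$.

[Why? Let $E\subseteq B$ be outside $J_{\pi,n}$. Then $(s,E)\le\pi$ does not omit $n$. So some $t\in T(P)$ properly extends $s$, has $f(t)=n$, and has its set $Z$ of new terms included in $E$. Now $(t,B\cap Z^\perp)$ is a position below $\pi$. It omits $n$, since no proper extension of $t$ gets the value $f(t)$. Hence $B\cap Z^\perp\in\mathcal D_{\pi,n}$.]

So it suffices to refute:

$(*)_2$ $B\in J_{\pi,n}$ for every position $\pi=(s,B)$ and every $n<\mu$.

Assume $(*)_2$. The ideal $I[P]$ is proper. By 3.3 there are $y$ and $M$ such that $f\in M$ and $M$ approaches $y$ modulo $I[P]$.

By induction on $n<\mu$ we choose a decreasing sequence of positions $\pi_n=(s_n,B_n)\in M$ such that $y\in B_n$ and $\pi_{n+1}$ omits $n$.

Let $\pi_0=(\langle\rangle,P)$. For limit $n$ let $\pi_n=(\bigcup_{m<n}s_m,\bigcap_{m<n}B_m)$. This is a position below the earlier ones, and it is in $M$ since ${}^{<\mu}M\subseteq M$.

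Given $\pi_n$, the model $M$ contains stacks witnessing $B_n\in J_{\pi_n,n}$. Let $C$ be a member of one of them with $y\in C$. Then $C\in M$ by 3.2(c), and $C$ is not a singleton by 3.2(b). So $C\in\mathcal D_{\pi_n,n}$. Choose in $M$ a position $\pi_{n+1}=(s_{n+1},C)\le\pi_n$ which omits $n$.

Finally let $t=(\bigcup_{n<\mu}s_n){}^\frown\langle y\rangle$. Then $t\in T(P)$. For every $n<\mu$, $t$ properly extends $s_{n+1}$ and has all its new terms in $B_{n+1}$. Hence $f(t)\ne n$ for every $n<\mu$, which is absurd. $\square_{4.2}$

In the next two claims $J$ is a narrow ideal on $Q$, and everything is computed in $Q$. We write $X\subseteq^*Y$ for $X\setminus Y\in J$.

**4.3 Claim.** For every $x\in Q$, the set $\{y\in x^\perp:y^\perp\not\subseteq^*x^\perp\}$ belongs to $J$.

*Proof.* Let $L(y)=\{z:z\le y\}$ and $U(y)=\{z:z\ge y\}$.

$(*)_1$ For all $y,y'\in Q$, either $L(y)\subseteq^*L(y')$ or $L(y')\subseteq^*L(y)$.

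[Why? Both sets are closed downwards. So every point of $L(y)\setminus L(y')$ is incomparable with every point of $L(y')\setminus L(y)$. If the first difference is not in $J$, it has a subset $Z$ with $Z^\perp\in J$. The second difference is included in $Z^\perp$.]

For $y\in x^\perp$ let $W_y=L(x)\setminus L(y)$. By $(*)_1$, any two of these sets are comparable under $\subseteq^*$. Moreover:

$(*)_2$ $W_y\subseteq y^\perp$.

[Why? Let $z\in W_y$. Then $z\not\le y$ by definition. Also $y\le z$ would give $y\le x$.]

$(*)_3$ The set $E=\{y\in x^\perp:W_y\notin J\}$ belongs to $J$.

[Why? Suppose not. Choose $Z\subseteq E$ with $|Z|\le\mu$ and $Z^\perp\in J$.

Let $y\in E$. If $W_y\subseteq^*W_z$ for all $z\in Z$, then $W_y\subseteq^*Z^\perp$ by $(*)_2$ and 3.1(b). This would give $W_y\in J$, which is false. So $W_z\subseteq^*W_y$ for some $z\in Z$.

By 3.1(b) there is therefore one $z\in Z$ such that
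$$E'=\{y\in E:W_z\subseteq^*W_y\}\notin J.$$
Choose $Z'\subseteq E'$ with $|Z'|\le\mu$ and $(Z')^\perp\in J$. By $(*)_2$ and 3.1(b) we get $W_z\subseteq^*(Z')^\perp$. So $W_z\in J$, contradicting $z\in E$.]

Thus $L(x)\subseteq^*L(y)$ for all $y\in x^\perp$ outside a member of $J$. The ideal $J$ is also narrow for the reversed order. So the same holds for $U(x)\subseteq^*U(y)$. For $y$ satisfying both inclusions,
$$y^\perp\setminus x^\perp\subseteq\bigl(L(x)\setminus L(y)\bigr)\cup\bigl(U(x)\setminus U(y)\bigr)\in J.$$
$\square_{4.3}$

**4.4 Claim.** If $Q$ has no grid and carries a narrow ideal $J$, then $T(Q)$ is not special.

*Proof.* Suppose $f:T(Q)\to\mu$ witnesses specialness. Let $T'$ be the set of $t\in T(Q)$ whose last term $x$ satisfies $x^\perp\subseteq^*z^\perp$ for every term $z$ of $t$.

For an antichain sequence $s$ and $n<\mu$, let $A(s,n)$ be the set of last terms of those $t\in T'$ which properly extend $s$ and have $f(t)=n$.

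As $J$ is proper, 3.3 gives $y\in Q$ and $M$ such that $f\in M$ and $M$ approaches $y$ modulo $J$. By induction on $n<\mu$ we choose antichain sequences $s_n\in M$, each extending the earlier ones, such that:

(a) $y$ is incomparable with every term of $s_n$;

(b) if $y\in A(s_n,n)$, then $s_{n+1}\in T(Q)$ and $f(s_{n+1})=n$.

Start with the empty sequence. At limits take unions, which lie in $M$ by 3.2(a). If $y\notin A(s_n,n)$, let $s_{n+1}=s_n$.

Suppose $y\in A(s_n,n)$. This set belongs to $M$, so by 3.4 there is $x\in A(s_n,n)\cap M$ with $y\in x^\perp$. Let $s_{n+1}\in T'\cap M$ witness that $x\in A(s_n,n)$. Then (b) holds.

For (a), let $z$ be a term of $s_{n+1}$. Then $z\in M$, and by the definition of $T'$ we have $x^\perp\setminus z^\perp\in J\cap M$. By 3.2(b) this set does not contain $y$. Hence $y\in z^\perp$.

Now let $t=(\bigcup_{n<\mu}s_n){}^\frown\langle y\rangle$. By (a), $t\in T(Q)$. In fact:

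$(*)$ $t\in T'$.

[Why? Let $z$ be a term of $t$ other than the last. Then $z\in M$ and $y\in z^\perp$. The exceptional set given by 4.3 for $z$ belongs to $J\cap M$, so it does not contain $y$. Hence $y^\perp\subseteq^*z^\perp$.]

Let $n=f(t)$. By $(*)$, $t$ witnesses that $y\in A(s_n,n)$. By (b), $s_{n+1}$ is a node of $T(Q)$ strictly below $t$ with the same value of $f$. This is a contradiction. $\square_{4.4}$

**4.5 Theorem.** Assume $\mu^{<\mu}=\mu$. For every partial order $P$ the following are equivalent:

(A) $P$ is a union of at most $\mu$ chains;

(B) $P$ has no grid and $T(P)$ is special.

*Proof.* (A) implies (B) by 1.3(1),(2).

Assume that (B) holds and (A) fails. By 4.2 some $Q\subseteq P$ carries a narrow ideal. This $Q$ has no grid, and $T(Q)\subseteq T(P)$ is special. That contradicts 4.4. $\square_{4.5}$

**4.5A Remark.** If all antichains of $P$ have cardinality $<\mu$, then the length function specializes $T(P)$. Such an order is therefore coverable iff it has no grid. For $\mu=\aleph_0$ this recovers Abraham's result [Ab87] that Galvin's conjecture holds for orders with no infinite antichain.

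## §5 Equivalence and Consistency

**5.1 Conclusion.** If $\mu^{<\mu}=\mu$, then $\mathrm{GC}_\mu$ and $\mathrm{RC}_\mu$ are equivalent. In particular, ZFC proves that Galvin's conjecture is equivalent to Rado's conjecture.

*Proof.* One direction is 1.3(3). For the other, assume $\mathrm{RC}_\mu$, and let $P$ be a partial order all of whose subsets of cardinality $\le\mu^+$ are coverable.

By 1.3(1), $P$ has no grid. By 1.3(2), every subset of $T(P)$ of cardinality $\le\mu^+$ is special. By $\mathrm{RC}_\mu$, $T(P)$ is special. By 4.5, $P$ is coverable. $\square_{5.1}$

The consistency of Galvin's conjecture now follows from that of Rado's conjecture [To83]. We add a direct proof, which covers every $\mu=\mu^{<\mu}$ and does not use §4. It is Todorcevic's argument for trees, with 3.4 supplying the missing step. A forcing is called $\mu^+$-closed if decreasing sequences of length $\le\mu$ have lower bounds.

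**5.2 Claim.** Assume $\mu^{<\mu}=\mu$. If $P$ is not coverable, then it remains so after any $\mu^+$-closed forcing $\mathbb Q$.

*Proof.* The forcing preserves $\mu^+$. So a grid remains a grid, and by 1.3(1) we may assume that $P$ has none.

Suppose $p_0$ forces that $\dot c:P\to\mu$ is a function whose fibres are chains. Let
$$R=\{(q,x,n):q\Vdash\dot c(x)=n\}.$$
By 3.3 choose $y$ and $M$ such that $\mathbb Q,p_0,R\in M$ and $M$ approaches $y$ modulo $I[P]$.

We choose a decreasing sequence $\langle p_n:n<\mu\rangle$ of conditions in $M$. At a limit stage the sequence so far belongs to $M$, so it has a lower bound in $M$. Given $p_n$, let
$$A_n=\{x\in P:(q,x,n)\in R\text{ for some }q\le p_n\}.$$
Then $A_n\in M$. If $y\notin A_n$, let $p_{n+1}=p_n$. Otherwise use 3.4 to choose $x_n\in A_n\cap M$ with $x_n\parallel y$, and choose $p_{n+1}\le p_n$ in $M$ forcing $\dot c(x_n)=n$.

Let $q$ be below all the $p_n$ and decide $\dot c(y)$, say as $n$. Then $y\in A_n$. So $q$ forces $\dot c(x_n)=\dot c(y)$, although $x_n\parallel y$. This is a contradiction. $\square_{5.2}$

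**5.3 Conclusion.** Assume that $\mu^{<\mu}=\mu$ and $\kappa>\mu$ is strongly compact. Then the Levy collapse $\mathrm{Col}(\mu^+,{<}\kappa)$ forces $\mathrm{GC}_\mu$. In particular, Galvin's conjecture is consistent relative to a strongly compact cardinal.

*Proof.* Let $G$ be generic. In $\mathbf V[G]$ we have $\kappa=\mu^{++}$ and $\mu^{<\mu}=\mu$. Let $P\in\mathbf V[G]$ be a partial order which is not coverable. We must find a subset of cardinality $\le\mu^+$ which is not coverable. So we may assume that the universe of $P$ is a cardinal $\lambda\ge\kappa$.

By strong compactness [Ka03, 22.17] there are an elementary embedding $j:\mathbf V\to N$ and a set $Y\in N$ such that:

(a) $j$ has critical point $\kappa$, and $N$ is closed under $\kappa$-sequences;

(b) $j''\lambda\subseteq Y\subseteq j(\lambda)$ and $N\models|Y|<j(\kappa)$.

The image of the collapse under $j$ is $\mathrm{Col}(\mu^+,{<}\kappa)\times\mathbb Q$, where $\mathbb Q=\mathrm{Col}(\mu^+,[\kappa,j(\kappa)))$. By (a), $\mathbb Q$ is the same in $N$ and in $\mathbf V$. It is $\mu^+$-closed in $\mathbf V[G]$, since $G$ adds no $\mu$-sequences of ground model elements.

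Let $H\subseteq\mathbb Q$ be generic over $\mathbf V[G]$. In $\mathbf V[G][H]$, lift $j$ to an elementary embedding $j:\mathbf V[G]\to N[G][H]$. In $N[G][H]$ the set $Y$ has cardinality $\le\mu^+$.

Suppose $Y$, as a suborder of $j(P)$, were a union of $\mu$ chains in $N[G][H]$. Their preimages under $j$ would cover $P$ by $\mu$ chains in $\mathbf V[G][H]$, contrary to 5.2.

So in $N[G][H]$ the order $j(P)$ has a subset of cardinality $\le\mu^+$ which is not coverable. By elementarity the same holds for $P$ in $\mathbf V[G]$. $\square_{5.3}$

**5.4 Remark.** 1) Rado's conjecture fails in $\mathbf L$ [To83]. So Galvin's conjecture is independent of ZFC, relative to a strongly compact cardinal.

2) By 5.1, every model of Rado's conjecture satisfies Galvin's conjecture. For $\mu=\aleph_0$ the model of 5.3 satisfies CH. Rado's conjecture is also consistent with $2^{\aleph_0}=\aleph_2$, relative to large cardinals (see [Zh20]), and hence so is Galvin's.

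3) Since $|T(P)|\le\lambda^\mu$ when $|P|\le\lambda$ and $\lambda$ is infinite, the proof of 5.1 is local. The instances of $\mathrm{RC}_\mu$ for trees of cardinality $\le\lambda^\mu$ give $\mathrm{GC}_\mu$ for orders of cardinality $\le\lambda$.

4) We have not determined whether $\mathrm{RC}_\mu$ implies $\mathrm{GC}_\mu$ when $\mu^{<\mu}>\mu$, for example when $\mu$ is singular.
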